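# Codimension two cycles on singular fibres and the Hitchin fibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Diaconescu, Donagi and Pantev identified the generic fibres of Hitchin systems of type ADE with intermediate Jacobians of Calabi–Yau threefolds. We extend this correspondence to the whole Hitchin base, nilpotent cone included, and to base schemes of any dimension. We first prove a representability theorem. For a flat projective morphism of smooth varieties with rationally connected general fibre, the codimension two cycles on the fibres form a derived Artin stack, however singular the special fibres are. We then prove an Abel–Jacobi theorem: for the subregular Slodowy slice, the stack of compactly supported cycles of degree one is canonically the stack of regular Higgs bundles.

## 1. Introduction

### 1.1. Introduction

Two constructions produce algebraic integrable systems from quite different data. Hitchin's construction [Hi] starts from Higgs bundles on a curve. That of Donagi and Markman [DM] starts from intermediate Jacobians of Calabi–Yau threefolds. Diaconescu, Donagi and Pantev [DDP] matched the two for groups of type ADE, using threefolds fibred in deformations of a Kleinian singularity. Beck [Be] treated the remaining simple groups. Lee and Lee [LL] treated $SL_n$-Higgs fields with simple poles, where the fibres are semi-abelian.

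These proofs compare variations of Hodge structure. They concern smooth threefolds over a curve, and they leave two questions open.

The first is what happens over the discriminant. There the threefold is singular and the Hitchin fibre contains the configurations that physicists call T-branes, such as nonzero nilpotent Higgs fields. Anderson, Heckman and Katz [AHK] observed that the classical intermediate Jacobian has no canonical limit there, and they studied these fields through the limiting mixed Hodge structure of a smoothing. One would like to read them off from the singular threefold itself.

The second is whether the base must be a curve. Higgs bundles on a surface are expected to correspond to Deligne cohomology classes on a Calabi–Yau fourfold [AEFS, §6.2].

Behind the first question is a general difficulty. The Jacobians in a family of curves extend over the singular members because the Picard functor is representable. We prove the analogous statement for codimension two cycles, and use it to answer both questions for regular Higgs bundles.

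### 1.2. Main results

We write $\mathbb Z(2)$ for the weight two motivic cohomology of Elmanto and Morrow [EM], in the étale form of §2.1. It is defined on singular and derived schemes and it detects nilpotents. We call the elements of $H^4(V,\mathbb Z(2))$ *cycles*. For a smooth variety $V$, this group contains $CH^2(V)$ with torsion quotient [Kah].

For a morphism $f:X\to Y$ and a derived scheme $T$ over $Y$, put
$$\mathbf M_{X}(T)=\operatorname{cofib}\big(\mathbb Z(2)(T)\to\mathbb Z(2)(X_T)\big),\qquad \mathcal{CH}^2_{X/Y}(T)=\tau^{\le0}\big(\mathbf M_{X}(T)[4]\big).$$
We regard the second complex as a space. Its points are cycles and its paths are rational equivalences.

**Theorem 1.1.** *Let $f:X\to Y$ be a flat projective morphism of smooth connected quasi-projective complex varieties, with rationally connected general fibre. Then $\mathcal{CH}^2_{X/Y}$ is a derived Artin $n$-stack for some $n$, locally of finite presentation over $Y$. Its relative tangent complex is the pullback of $Rf_*\mathbb L_{X/Y}[2]$. In particular, it is smooth over $Y$ if $H^k(X_y,\mathbb L_{X_y})=0$ for all $k>2$ and all $y$.*

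The special fibres may be reducible or non-reduced. On a smooth fibre the cycles form the Deligne cohomology group, which is an extension of the Hodge classes by the intermediate Jacobian (Proposition 2.4). For example, the intermediate Jacobians of smooth cubic threefolds extend to a smooth group stack over the space $\mathbb P^{34}$ of all cubics (Example 2.5).

Now let $G$ be simple, simply connected and of type ADE. Let $S\to\mathfrak c=\mathfrak t/W$ be the subregular Slodowy slice and put $\mathfrak C=[\mathfrak c/\mathbb G_m]$. A map $Y\to\mathfrak C$ gives a line bundle $L$ and a point $b$ of the Hitchin base $B=\bigoplus_i H^0(Y,L^{d_i})$. Pulling back $S$ gives a fibration in surfaces $X_b\to Y$, which is Calabi–Yau when $Y$ is smooth and $L=K_Y$.

Let $\mathcal H^{reg}\to\mathfrak C$ be the stack of regular Higgs bundles. It is a gerbe under the regular centralizer $J$. Let $\mathcal Z\to\mathfrak C$ be the stack of cycles on the slice with compact support in the fibres (§4.2). A point $x$ in the smooth locus of a fibre determines a cycle $\mathrm{cl}(x)$. Since $x$ is a regular element of $\mathfrak g$, it also determines a Higgs bundle $\tau(x)$.

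**Theorem 1.2.** *The stack $\mathcal Z$ is smooth over $\mathfrak C$ and is the disjoint union of the stacks $\mathcal Z^d$ of cycles of degree $d\in\mathbb Z$.*

1. *There is an isomorphism of group stacks $\mathcal Z^0\simeq BJ$.*
2. *There is an isomorphism of $J$-gerbes $\mathrm{AJ}:\mathcal Z^1\to\mathcal H^{reg}$, together with an isomorphism $\mathrm{AJ}\circ\mathrm{cl}\simeq\tau$. This pair is unique up to unique isomorphism.*

We write $H^4_c(X_b/Y,\mathbb Z(2))$ for the group of cycles on $X_b$ with compact support in the fibres.

**Corollary 1.3.** *Let $Y$ be any complex scheme of finite type and let $b$ be any point of the Hitchin base. Isomorphism classes of regular Higgs bundles with invariants $b$ correspond canonically to classes of degree one in $H^4_c(X_b/Y,\mathbb Z(2))$. The subgroup of degree zero is $H^1(Y,J_b)$. For projective $Y$, the correspondence is an isomorphism of moduli stacks over all of $B$.*

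In §5.2 we derive three consequences:

- a framed version;
- a description of nilpotent Higgs bundles as cycles on the singular variety $X_0$;
- for smooth $X_b$ of any dimension, a description of the entire Hitchin fibre by Deligne cohomology.

The results have the following limits. When $X_b$ is singular we describe the regular locus of the Hitchin fibre, and not its complement. We do not treat groups that are not simply laced, and we do not repeat the comparison of symplectic forms in [DDP, Be, LL]. Theorem 1.1 asserts no separatedness property.

### 1.3. Related work

Benoist and Wittenberg [BW] defined a functor of codimension two cycles by K-theory and proved it representable for smooth geometrically rational threefolds over a field. They also suggested applications to families. Schnell [Sc] extended families of intermediate Jacobians analytically, using Hodge modules.

Our proof of Theorem 1.1 uses the decomposition of the diagonal of Bloch and Srinivas [BS], applied to relative correspondences in the sense of Corti and Hanamura [CH]. The point is that a decomposition on the smooth total space continues to act on K-theory after any derived base change. The formula for the tangent complex extends Bloch's formula $H^2(\Omega^1)$ for the tangent space to $CH^2$ [Bl].

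Kanev [Kan] related Chow groups of smooth del Pezzo pencils to Prym–Tyurin varieties. Cylinder maps between spectral covers and fourfolds are used in F-theory [CD, DW]. In type A, Collinucci and Savelli [CS] proposed matrix factorizations as a description of T-branes on the singular space. Theorem 1.2 was suggested by Srinivas's discovery of additive classes in $K_1$ of a quadric cone [Sr]. On the Hitchin side we rely on Donagi–Gaitsgory [DG] and Ngô [Ng].

### 1.4. Plan

Section 2 proves Theorem 1.1. Section 3 recalls the gerbe of regular Higgs bundles. Section 4 constructs the Calabi–Yau fibrations and the stack $\mathcal Z$. Section 5 proves Theorem 1.2 and its consequences. Appendix A proves the form of Riemann–Roch used in Section 2.

### 1.5. Notation

- All schemes are over $\mathbb C$, and complexes are graded cohomologically.
- $V_T$ is the derived base change of $V$ to $T$, and $V_T^{cl}$ is its underlying classical scheme.
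- $\mathbb T\subset G$ is a maximal torus, with Lie algebra $\mathfrak t$, Weyl group $W$ and cocharacter lattice $\Lambda$. Thus $\Lambda$ is the coroot lattice.
- $\chi:\mathfrak g\to\mathfrak c$ is the adjoint quotient, and $d_i$ are the degrees of the basic invariants.
- $W_t$ is the stabilizer of $t\in\mathfrak t$.

## 2. The stack of codimension two cycles

### 2.1. Motivic cohomology

We use the following properties of the complexes $\mathbb Z(j)^{mot}$ on quasi-compact quasi-separated derived schemes. They are in [EM, Theorem 1.1, §§1.2, 1.5, 4.5] and [Bo, Corollaries 4.56, 4.60]. Put $\mathbb Q(j)=\mathbb Z(j)^{mot}\otimes\mathbb Q$.

**(M1)** They are finitary Nisnevich sheaves, and they agree with Bloch's complexes on smooth varieties. There is a natural multiplicative equivalence $K(V)_{\mathbb Q}\simeq\bigoplus_{j\ge0}\mathbb Q(j)(V)[2j]$. In particular $\mathbb Q(j)$ is an étale sheaf, because rational K-theory is one.

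**(M2)** For classical $V$, we have $\mathbb Z(0)^{mot}(V)=R\Gamma_{cdh}(V,\mathbb Z)$, and the map $R\Gamma_{Nis}(V,\mathbb G_m)[-1]\to\mathbb Z(1)^{mot}(V)$ is an equivalence in degrees $\le3$. For Noetherian $V$, the complex $\mathbb Z(j)^{mot}(V)$ lies in degrees $\le j+\dim V$.

**(M3)** Let $V_0\to V$ be a closed immersion defined on $\pi_0$ by a nilpotent ideal. Then, naturally,
$$\operatorname{fib}\big(\mathbb Z(j)^{mot}(V)\to\mathbb Z(j)^{mot}(V_0)\big)\simeq\operatorname{fib}\big(R\Gamma(V,L\Omega^{<j}_{/\mathbb Q})\to R\Gamma(V_0,L\Omega^{<j}_{/\mathbb Q})\big)[-1].$$
This follows from the cartesian square that defines $\mathbb Z(j)^{mot}$, since its cdh terms and Hodge-completed derived de Rham cohomology are nil-invariant.

**(M4)** There are compatible natural maps $\mathbb Z(j)^{mot}(V)/n\to R\Gamma_{\acute et}(V,\mu_n^{\otimes j})$.

Using (M4), we define
$$\mathbb Z(j)(V)=\operatorname{fib}\big(\mathbb Q(j)(V)\to R\Gamma_{\acute et}(V,\mathbb Q/\mathbb Z(j))\big).\tag{2.1}$$
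This is a finitary étale sheaf satisfying (M3). Its rationalization is $\mathbb Q(j)$, and its reduction modulo $n$ is étale cohomology. On smooth varieties it is the usual étale motivic cohomology. In particular $\mathbb Z(1)=\mathbb G_m[-1]$ there.

### 2.2. Decomposition of the diagonal

Fix $f:X\to Y$ as in Theorem 1.1 and write $\mathbf M=\mathbf M_X$. By Kollár's theorem [Ko, Theorem 7.1],
$$Rf_*\mathcal O_X=\mathcal O_Y.\tag{2.2}$$

A *test object* $T$ is one of two things:

- an affine scheme over $Y$;
- the tower $(\operatorname{Spec}R_n)_n$, where $(R,\mathfrak m)$ is a complete Noetherian local ring over $Y$ and $R_n=R/\mathfrak m^n$.

The value of a functor such as $K_{\mathbb Q}$, $\mathbb Q(j)$ or $\mathbf M_{\mathbb Q}$ on a tower means the homotopy limit of its values. Below, *natural* means compatible with maps of affine schemes and with restriction from $\operatorname{Spec}R$ to its tower.

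For a smooth quasi-projective variety $V$ over $Y$, not necessarily flat, put $h(V)=\pi_*K(V_T)_{\mathbb Q}$. By (M1) there is a natural decomposition into weights
$$h(V)=\bigoplus_{j\geq 0}h^{(j)}(V),\qquad h^{(j)}_a(V)=H^{2j-a}(V_T,\mathbb Q(j)).$$
For a tower, the sum commutes with the limit. Indeed, by (M2) and (M3), $\mathbb Q(j)(V_{R_n})$ lies in degrees $\le j+\dim V+1$ for every $n$. The decomposition is compatible with pullbacks and with the action of the graded ring $K_0(V)_{\mathbb Q}$.

For affine $T$ we have $\operatorname{Perf}(V_T)=\operatorname{Perf}(V)\otimes_{\operatorname{Perf}(Y)}\operatorname{Perf}(T)$ [BFN]. So every exact $\operatorname{Perf}(Y)$-linear functor $\operatorname{Perf}(V)\to\operatorname{Perf}(V')$ induces a natural map $h(V)\to h(V')$. This construction respects composition and is additive in exact triangles. Hence $h$ has pushforwards along projective morphisms, and it satisfies the projection formula, transversal base change and the projective bundle formula.

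**Lemma 2.1.** *Let $i:V\to V'$ be a projective $Y$-morphism of smooth connected quasi-projective varieties, and put $c=\dim V'-\dim V$. Then $i_*h^{(j)}(V)\subset\bigoplus_{j'\ge j+c}h^{(j')}(V')$.*

This is a consequence of Adams–Riemann–Roch. We prove it in Appendix A.

**Lemma 2.2.** *There is a projective morphism $i:V\to X$, where $V$ is smooth and all its components have dimension less than $\dim X$, with the following property. There are natural degree-preserving maps $\alpha_0:h(X)\to h(Y)$ and $\alpha:h(X)\to h(V)$ such that*
$$\mathrm{id}=f^*\alpha_0+i_*\alpha.$$

*Proof.* A coherent sheaf $\mathcal F$ on $X\times_YX$ defines the functor $Rpr_{2*}(pr_1^*(-)\otimes^L\mathcal F)$. It is $\operatorname{Perf}(Y)$-linear, and it preserves perfect complexes because $X$ is smooth. So $G_0(X\times_YX)_{\mathbb Q}$ acts naturally on $h(X)$, and the diagonal acts as the identity.

Let $d$ be the relative dimension and $\mathcal O(1)$ a relatively very ample bundle. Let $\zeta\in K_0(X)_{\mathbb Q}$ be $(1-[\mathcal O(-1)])^d$ divided by the degree of the fibres. The generic fibre of $pr_2$ is rationally connected, so its zero-cycles with rational coefficients are determined by their degree. Thus $[\mathcal O_\Delta]-pr_1^*\zeta$ vanishes on that fibre.

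By localization and resolution of singularities, this difference is a rational combination of classes $[Rr_*\mathcal O_Z]$. Here $Z$ is smooth, $r=(r_1,r_2):Z\to X\times_YX$ is projective, and $r_2$ is not dominant. We may choose each $Z$ so that $r_2$ factors through a resolution of $r_2(Z)$. Let $V$ be the disjoint union of these resolutions.

The class $[Rr_*\mathcal O_Z]$ acts by $r_{2*}r_1^*$, which factors through $i_*$. By flat base change, $pr_1^*\zeta$ acts by $x\mapsto f^*f_*(\zeta x)$. ∎

**Proposition 2.3.** *For every test object $T$ and every $k$, the group $H^k(\mathbf M_{\mathbb Q}(T))$ is naturally a retract of*
$$H^{k-2}(V_T,\mathbb Q(1))\oplus H^{k-4}(V_T,\mathbb Q(0)).$$

*Proof.* Let $\pi^{(2)}$ and $\pi^{(\le1)}$ denote the projections to the indicated weights. By (2.2), $\pi^{(2)}f_*$ is a left inverse of $f^*$ in weight two. So $H^k(\mathbf M_{\mathbb Q}(T))$ is the cokernel of $f^*$ on $h^{(2)}_{4-k}$, and this cokernel is naturally a summand of $h^{(2)}_{4-k}(X)$.

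For $x\in h^{(2)}(X)$, Lemmas 2.1 and 2.2 give
$$x\equiv\pi^{(2)}i_*\,\pi^{(\le1)}\alpha(x)\pmod{f^*h^{(2)}(Y)}.$$
So the identity of the cokernel factors naturally through $h^{(0)}_{4-k}(V)\oplus h^{(1)}_{4-k}(V)$. ∎

### 2.3. Representability

We apply Lurie's theorem [Lu, Theorem 7.1.6]; see also [Pr]. It states that a space-valued functor $F$ on derived affine schemes over $Y$ is a derived Artin $n$-stack, locally almost of finite presentation, if it has the following properties.

- (a) It is an étale sheaf and commutes with filtered colimits of uniformly truncated rings.
- (b) It is nilcomplete and infinitesimally cohesive, and it has a cotangent complex.
- (c) Its values on ordinary rings are $n$-truncated.
- (d) For every complete Noetherian local ring $R$, the map $F(R)\to\lim_\ell F(R_\ell)$ is an equivalence.

*Proof of Theorem 1.1.* Property (a) follows from §2.1.

**Step 1: deformation theory.** Put $E=Rf_*\mathbb L_{X/Y}$, a perfect complex. For $T=\operatorname{Spec}R$, consider the cofibre of
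$$R\Gamma(T,L\Omega^{<2}_{/\mathbb Q})\to R\Gamma(X_T,L\Omega^{<2}_{/\mathbb Q}).$$
By (2.2), its Hodge graded piece of degree zero vanishes. By (2.2) and the transitivity triangle, its graded piece of degree one is $(E\otimes R)[-1]$.

Suppose that $R'\to R$ is surjective on $\pi_0$ with nilpotent kernel. Then (M3) gives a natural equivalence
$$\operatorname{fib}\big(\mathbf M(R')\to\mathbf M(R)\big)\simeq\big(E\otimes_{\mathcal O_Y}\operatorname{fib}(R'\to R)\big)[-2].\tag{2.3}$$
Applied to $R\to\tau_{\le n}R$, this gives nilcompleteness. In a pullback square of such maps, parallel arrows have the same fibre, so (2.3) gives infinitesimal cohesiveness.

Now take $R'=R\oplus I$ with $I$ a connective module. After translation by the group law, the space of lifts of any $R$-point is $\operatorname{Map}_R(E^\vee[-2]\otimes R,I)$, naturally in $R$ and $I$. So the cotangent complex exists and is the pullback of $E^\vee[-2]$. This proves (b).

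**Step 2: truncatedness.** Let $R$ be an ordinary ring and let $V$ be as in Lemma 2.2. Put
$$N(R)=\operatorname{fib}\big(R\Gamma(V_R,\mathcal O)\to R\Gamma(V_R^{cl},\mathcal O)\big).$$
By (M3) we have $\mathbb Q(0)(V_R)=\mathbb Q(0)(V_R^{cl})$, and there is an exact triangle
$$N(R)[-1]\to\mathbb Q(1)(V_R)\to\mathbb Q(1)(V_R^{cl}).\tag{2.4}$$
Since $Y$ is regular, $N(R)$ lies in degrees $\ge-\dim Y$. By (M2) and Proposition 2.3, the complex $\mathbf M_{\mathbb Q}(R)$ is bounded below independently of $R$. The same holds for étale cohomology, so (2.1) gives (c).

**Step 3: algebraization.** Let $R$ be complete, Noetherian and local. We must show that $\mathbf M(R)\to R\lim\mathbf M(R_n)$ is bijective on $H^k$ for $k\le4$.

By proper base change over a henselian base, the étale terms in (2.1) are the same for $R$ and for every $R_n$. By the five lemma, it suffices to treat $\mathbf M_{\mathbb Q}(R)\to R\lim\mathbf M_{\mathbb Q}(R_n)$. By Proposition 2.3, it then suffices to show that
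$$H^k(V_R,\mathbb Q(j))\to H^k\big(R\lim\mathbb Q(j)(V_{R_n})\big)$$
is bijective for $j=0$, $k\le0$ and for $j=1$, $k\le2$.

The first case says that $V_R$ and its closed fibre have the same connected components. This holds because $V$ is proper over $Y$.

For the second case we use (2.4). The complex $R\Gamma(V_R,\mathcal O)$ is perfect over $R$, hence complete. Together with the theorem on formal functions for $V_R^{cl}$, this gives $N(R)\simeq R\lim N(R_n)$. By the five lemma and (M2), we are reduced to showing that
$$R\Gamma_{Nis}(V_R^{cl},\mathbb G_m)_{\mathbb Q}\to R\lim\big(R\Gamma_{Nis}(V_{R_n}^{cl},\mathbb G_m)_{\mathbb Q}\big)$$
is bijective on $H^0$ and $H^1$.

Without rationalization, this is Grothendieck's existence theorem for the groupoid of line bundles. Rationalization commutes with this particular limit, because the fibre of the map from the $n$-th term to the first is already a complex of $\mathbb Q$-vector spaces. This proves (d).

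Lurie's theorem now applies. The cotangent complex is perfect, so the stack is locally of finite presentation. Under the vanishing hypothesis of the theorem, $E[2]$ has Tor-amplitude in degrees $\le0$, which means that the stack is smooth. ∎

### 2.4. Comparison with Deligne cohomology

On smooth varieties there is a natural cycle map from $\mathbb Z(j)$ to the Deligne complex $\mathbb Z(j)_{\mathcal D}$, which is an equivalence modulo every $n$ [RS]. Define $\mathbf M_{\mathcal D}$ in the same way as $\mathbf M$, using $\mathbb Z(2)_{\mathcal D}$.

**Proposition 2.4.** *If $Y$ is projective, the cone of $\mathbf M(Y)\to\mathbf M_{\mathcal D}(Y)$ has no cohomology in degrees $\le4$.*

*Proof.* The cone is rational. So it suffices to show that the rationalized map is bijective in degrees $k\le4$ and injective in degree $5$.

Run the proof of Lemma 2.2 in the Chow group of $X\times_YX$. The resulting correspondences act on both theories, compatibly with the cycle map. They exhibit our map in degree $k$ as a retract of a sum of maps
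$$H^{k-2c}(V,\mathbb Q(2-c))\to H^{k-2c}_{\mathcal D}(V,\mathbb Q(2-c)),$$
where $V$ is smooth and projective and $c\ge1$.

These maps are bijective for $k\le4$. Indeed, the only nonzero groups are $H^0(V,\mathcal O^\times)_{\mathbb Q}$, $\operatorname{Pic}(V)_{\mathbb Q}$ and $H^0(V,\mathbb Q)$, on both sides. For $k=5$ the sources vanish. ∎

Taking $Y$ to be a point gives $H^4(X_y,\mathbb Z(2))\cong H^4_{\mathcal D}(X_y,\mathbb Z(2))$ for each smooth fibre.

**Example 2.5.** Let $X\to\mathbb P^{34}$ be the universal cubic hypersurface in $\mathbb P^4$. Its total space is smooth. For every fibre we have
$$\mathbb L_{X_y}=[\mathcal O(-3)\to\Omega^1_{\mathbb P^4}]|_{X_y}.$$
By Bott's formula, $\mathcal O_{X_y}(-3)$ has only $H^3=\mathbb C^5$, and $\Omega^1_{\mathbb P^4}|_{X_y}$ has only $H^1=\mathbb C$. So $\mathbb L_{X_y}$ has only $H^1=\mathbb C$ and $H^2=\mathbb C^5$. Hence $\mathcal{CH}^2_{X/\mathbb P^{34}}$ is smooth, with a five-dimensional space of first-order deformations at every point, even over a triple hyperplane.

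## 3. Moduli of regular Higgs bundles

### 3.1. The Hitchin stack

Fix a subregular $\mathfrak{sl}_2$-triple $(e_+,e_0,e_-)$ in $\mathfrak g$. Choose $m\in\{1,2\}$ and a cocharacter $\gamma$ of $G$ with
$$\operatorname{Ad}\gamma(z)\,e_\pm=z^{\pm m}e_\pm.$$
One can always take $m=2$ and the cocharacter defined by $e_0$. For $SL_n$ one can take $m=1$, since the weight on the Jordan block of size one can be chosen to make the determinant trivial.

Let $z\in\mathbb G_m$ act on $\mathfrak g$ and $\mathfrak t$ by $z^m$, and put
$$\mathcal H=[\mathfrak g/(G\times\mathbb G_m)]\longrightarrow\mathfrak C=[\mathfrak c/\mathbb G_m].$$
A map $Y\to\mathfrak C$ consists of a line bundle $M$ and a point $b\in\bigoplus_i H^0(Y,L^{d_i})$, where $L=M^{m}$. So for $m=2$ we have chosen a square root of $L$, and for $m=1$ the bundle $L$ is arbitrary.

A lift of this map to $\mathcal H$ is a $G$-bundle $P$ with a section $\varphi$ of $\operatorname{ad}P\otimes L$ such that $\chi(\varphi)=b$. It is *regular* if $\varphi$ is regular at every point. The regular Higgs bundles form the open substack $\mathcal H^{reg}$.

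### 3.2. Cameral description

Let $p:[\mathfrak t/\mathbb G_m]\to\mathfrak C$ be the universal cameral cover. We use the following results of [DG] and [Ng, §§2.1–2.4].

The map $\mathcal H^{reg}\to\mathfrak C$ is a gerbe banded by a smooth commutative group scheme $J$. The Lie algebra of its pullback $J_b$ is $\bigoplus_i L^{1-d_i}$. Moreover, $J$ is the subgroup of $(p_*\mathbb T)^W$ consisting of the sections on which no root $\beta$ takes the value $-1$ along the fixed locus of $s_\beta$.

In our case this last condition is automatic. Every coroot is primitive in $\Lambda$. So for any abelian group $A$, the formula $s_\beta x=x-\beta^\vee\otimes\beta(x)$ gives
$$(\Lambda\otimes A)^{s_\beta}=\ker(\beta:\Lambda\otimes A\to A).\tag{3.1}$$
Therefore
$$J=(p_*\mathbb T)^W.\tag{3.2}$$

## 4. Calabi–Yau fibrations

### 4.1. Construction

Let $S=e_++\ker\operatorname{ad}e_-$, and let $\sigma:S\to\mathfrak c$ be the restriction of $\chi$. The group $\mathbb G_m$ acts on $S$ by $z\cdot s=z^m\operatorname{Ad}\gamma(z)^{-1}s$. For $Y\to\mathfrak C$ we put
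$$\pi:X_b=Y\times_{\mathfrak C}[S/\mathbb G_m]\to Y.$$
The Kostant–Kirillov form trivializes $\omega_{X_b/Y}\otimes\pi^*L$. So for smooth $Y$ we have $\omega_{X_b}=\pi^*(K_Y\otimes L^{-1})$.

The smooth locus of $\sigma$ is $S^{reg}=S\cap\mathfrak g^{reg}$. Its inclusion in $\mathfrak g$ and the homomorphism $z\mapsto(\gamma(z)^{-1},z)$ define the tautological map
$$\tau:[S^{reg}/\mathbb G_m]\to\mathcal H^{reg}.$$

We recall the results of Brieskorn and Slodowy [Sl].

**(S1)** The map $\sigma$ is the semiuniversal deformation of the Kleinian singularity $S_0$. It is equivariant for the contracting action defined by the triple, which has positive weights on $S$ and on $\mathfrak c$.

**(S2)** The Grothendieck resolution restricts to a simultaneous minimal resolution $\widetilde S\to S\times_{\mathfrak c}\mathfrak t$. It is an isomorphism over $S^{reg}$, and $\widetilde S\to\mathfrak t$ is topologically trivial. The fibres $\widetilde S_t$ have the homotopy type of a tree of spheres.

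**(S3)** The line bundles $\mathcal L_\lambda$ pulled back from the flag variety identify $\Lambda^\vee$ with $H^2(\widetilde S_t,\mathbb Z)$. Dually, they identify $\Lambda$ with $H^2_c(\widetilde S_t,\mathbb Z)$. Over the regular locus of $\mathfrak t$ these identifications are $W$-equivariant. The intersection form is minus the Cartan form. The exceptional curves in $\widetilde S_t$ form trees, and their classes are, up to sign, the simple coroots of $W_t$.

The next lemma is the usual weighted compactification; compare [Sa].

**Lemma 4.1.** *There is an equivariant flat projective family $\overline S\to\mathfrak c$ containing $S$ as an open subset, with $\overline S$ smooth. The family is smooth along $\partial=\overline S\setminus S$, and $\partial$ is a relative simple normal crossing divisor. The components $\partial_1,\dots,\partial_\nu$ are $\mathbb P^1$-bundles over $\mathfrak c$, they meet along sections, and their dual graph is a tree.*

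*Proof.* By (S1), $S$ is a hypersurface $F+\sum u_ig_i=0$ in $\mathbb A^3\times\mathfrak c$. Here $F$ is weighted homogeneous and each $g_i$ has smaller weight than $F$. Homogenize with a variable $w$ of weight one, giving the $u_i$ weight zero. We obtain a hypersurface in a weighted projective stack over $\mathfrak c$.

Since $F$ has an isolated singularity, this hypersurface is smooth over $\mathfrak c$ along $w=0$. The divisor $w=0$ is the constant family $[(S_0\setminus0)/\mathbb G_m]\times\mathfrak c$, whose coarse space is $\mathbb P^1\times\mathfrak c$. Near this divisor the coarse hypersurface is étale locally the product of $\mathfrak c$ with a cyclic quotient of a plane, and the divisor is the image of a coordinate line.

Resolve these quotient singularities minimally. This attaches chains of $\mathbb P^1$-bundles to $\mathbb P^1\times\mathfrak c$. The action defined by $\gamma$ commutes with the contracting action, so it extends to the resolution. ∎

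Gluing $\widetilde S$ to a neighbourhood of $\partial\times_{\mathfrak c}\mathfrak t$ gives a smooth proper family $\widehat S\to\mathfrak t$. It comes with a proper map $\rho:\widehat S\to\overline S$ of generic degree $|W|$. The central fibre of $\widehat S$ is unirational, so all its fibres are rational surfaces.

**Lemma 4.2.** *Let $t\in\mathfrak t$ lie over $y\in\mathfrak c$.*

1. *Intersection with the boundary gives an exact sequence $0\to\Lambda\to\operatorname{Pic}(\widehat S_t)\to\mathbb Z^\nu\to0$. The matrix $(\partial_i\cdot\partial_j)$ is nondegenerate.*
2. *We have $H^k_c(S_y,\mathbb Q/\mathbb Z)=0$ for $k=0,1,3$. Pullback to $\widetilde S_t$ identifies $H^2_c(S_y,\mathbb Q/\mathbb Z)$ with $(\Lambda\otimes\mathbb Q/\mathbb Z)^{W_t}$.*

*Proof.* (1) The sequence is the cohomology sequence of the pair $(\widehat S_t,\partial_t)$, since $H^1(\partial_t)=0$ and $H^3_c(\widetilde S_t)=0$. It shows that the boundary classes are independent and that their orthogonal complement is $\Lambda$. Since $\Lambda$ is definite, their span is nondegenerate.

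(2) The map $\widetilde S_t\to S_y$ contracts trees of rational curves. This gives the vanishing for $k\le1$, and an exact sequence
$$0\to H^2_c(S_y,\mathbb Q/\mathbb Z)\to\Lambda\otimes\mathbb Q/\mathbb Z\to(\mathbb Q/\mathbb Z)^l\to H^3_c(S_y,\mathbb Q/\mathbb Z)\to0.$$
By (S3), the middle map is given up to signs by the $l$ simple roots of $W_t$. It is surjective because these roots are independent. Its kernel is the group of invariants by (3.1). ∎

**Lemma 4.3.** *If $Y$ and $X_b$ are smooth, every Higgs bundle with invariants $b$ is regular.*

*Proof.* Work in local trivializations and suppose that $\varphi(y)$ is not regular. By the Jordan decomposition, $\varphi(y)$ lies in the closure of a subregular orbit in $\chi^{-1}(b(y))$.

This orbit meets $S$. Indeed, the closure of the cone over it contains a nilpotent orbit of the same dimension, and hence contains $e_+$. The set $G\cdot S$ is open, conical and contains $e_+$.

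Let $s$ be a point of the intersection. Choose a nonzero covector at $b(y)$ that annihilates the image of $d\chi_s$. It annihilates the image of $d\chi$ along the whole orbit closure, and in particular at $\varphi(y)$. So it annihilates the images of both $db_y$ and $d\sigma_s$. The Jacobian criterion shows that $X_b$ is singular at $(y,s)$, a contradiction. ∎

### 4.2. Cycles with compact support

For $T\to\mathfrak C$, write $X$, $\overline X$ and $\partial_i$ for the pullbacks to $T$ of $S$, $\overline S$ and its boundary components. Define
$$\mathbf M_c(T)=\operatorname{fib}\Big(\mathbf M_{\overline X}(T)\to\bigoplus_i\mathbf M_{\partial_i}(T)\Big),\qquad\mathcal Z(T)=\tau^{\le0}\big(\mathbf M_c(T)[4]\big),$$
and put $H^k_c(X/T,\mathbb Z(2))=H^k(\mathbf M_c(T))$.

Since the dual graph is a tree, $\mathbf M_c(T)$ is also the total complex of
$$\mathbb Z(2)(\overline X)\to\bigoplus_i\mathbb Z(2)(\partial_i)\to\bigoplus_{i<j}\mathbb Z(2)(\partial_i\cap\partial_j).$$
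In particular $\mathbf M_c(T)/n=R\Gamma_{\acute et}(T,R\pi_!\mu_n^{\otimes2})$, which explains the notation.

**Proposition 4.4.** *The stack $\mathcal Z$ is an Artin stack, smooth over $\mathfrak C$.*

*Proof.* We may pull back to $\mathfrak c$. There $\mathcal Z$ is the fibre of $\mathcal{CH}^2_{\overline S/\mathfrak c}\to\prod_i\mathcal{CH}^2_{\partial_i/\mathfrak c}$, and Theorem 1.1 applies to each term. At a point over $y$, the tangent complex is
$$\operatorname{fib}\big(R\Gamma(\overline S_y,\mathbb L_{\overline S_y})\to\mathbb C^\nu[-1]\big)[2].$$
Since $\overline S_y$ is a surface, this complex lies in degrees $\le0$. ∎

Suppose that $T$ is smooth over $\mathfrak C$ and that $x$ is a section of the smooth locus $X^{reg}$ of $X\to T$. Then $x(T)$ is a smooth subvariety of codimension two in the smooth variety $\overline X$, and it misses the boundary. By purity, $\mathbb Z(2)$ with supports in $x(T)$ is $R\Gamma_{\acute et}(T,\mathbb Z)[-4]$. The class $1$ therefore defines a point of $\mathcal Z(T)$, naturally in $(T,x)$. Since $S^{reg}$ is smooth over $\mathfrak c$, we obtain a morphism
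$$\mathrm{cl}:[S^{reg}/\mathbb G_m]\to\mathcal Z.$$

## 5. The correspondence over the whole Hitchin base

### 5.1. Isomorphism of gerbes

Proposition 4.4 lets us compute using only smooth varieties, by the following standard fact.

**Lemma 5.1.** *Restriction to the site of schemes smooth over $\mathfrak C$, with the étale topology, is fully faithful on higher Artin stacks that are smooth over $\mathfrak C$.*

*Proof.* A smooth atlas has sections étale locally. So a smooth stack is the colimit of the Čech nerve of an atlas, both on the big site and on the smooth site. The terms of the nerve are again smooth over $\mathfrak C$. By induction on the geometric level, the stack is the left Kan extension of its restriction. ∎

**Theorem 5.2.** *On the site of schemes smooth over $\mathfrak C$, the cohomology sheaves of $\mathbf M_c$ vanish in degrees $\le2$. In degrees $3$ and $4$ they are $J$ and $\mathbb Z$.*

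*Proof.* Let $T$ be smooth over $\mathfrak C$. Working locally, we trivialize $M$, so that $T$ maps to $\mathfrak c$. Let $\widetilde T=T\times_{\mathfrak c}\mathfrak t$, and let $\widehat X\to\widetilde T$ be the pullback of $\widehat S$. The varieties $\overline X$, $\widetilde T$ and $\widehat X$ are smooth, and the complement of the discriminant is dense in each of them.

Define $\widehat{\mathbf M}_c$ for $\widehat X\to\widetilde T$ as in §4.2. Pullback gives $\rho^*:\mathbf M_c(T)\to\widehat{\mathbf M}_c(\widetilde T)$.

It suffices to compute stalks at closed points. Let $R$ be the strict henselization of $T$ at a closed point over $y\in\mathfrak c$. Then $\widetilde R=\mathcal O(\widetilde T\times_T\operatorname{Spec}R)$ is a product of strictly henselian regular local rings, indexed by the points $t\in\mathfrak t$ over $y$.

**Step 1: the simultaneous resolution.** The group $\operatorname{Pic}(\widehat S_t)$ is generated by the boundary classes and extensions of the $\mathcal L_\lambda$. So a basis of it lifts to line bundles on $\widehat S$. Some product of two divisor classes has degree one on the fibres. Cup products with these classes give a map
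$$\operatorname{Pic}(\widehat S_t)\otimes\mathbb Z(1)(\widetilde T)[-2]\ \oplus\ \mathbb Z(0)(\widetilde T)[-4]\longrightarrow\mathbf M_{\widehat X}(\widetilde T).$$

This map is an equivalence. Modulo $n$, this follows from proper base change. Rationally, consider the analogous maps in all weights. Localization on the base reduces the claim to a field, and transfers reduce it to an algebraically closed field. There it follows from the blow-up formula, since the surface is rational.

Likewise each boundary component contributes $\mathbb Z(1)[-2]$. By Lemma 4.2(1),
$$H^k(\widehat{\mathbf M}_c(\widetilde R))=\begin{cases}0,&k\le2,\\ \Lambda\otimes\widetilde R^\times,&k=3,\\ H^0(\operatorname{Spec}\widetilde R,\mathbb Z),&k=4.\end{cases}\tag{5.1}$$

Away from the discriminant, $\rho$ is a Galois cover with group $W$. By (S3), the induced action in degree three is the diagonal action on $\Lambda$ and on units. A unit is determined by its restriction to a dense open subset, so the image of $\rho^*$ in degree three is $W$-invariant. By (3.2) we obtain a natural map
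$$\rho^*:H^3(\mathbf M_c(R))\to J(R).\tag{5.2}$$

**Step 2: rational coefficients.** Choose a section of a boundary component. Restriction to this section and cup product with the boundary classes give a decomposition
$$H^k(\overline X_R,\mathbb Q(2))=H^k(R,\mathbb Q(2))\oplus H^{k-2}(R,\mathbb Q(1))^{\oplus\nu}\oplus H^k(\mathbf M_c(R))_{\mathbb Q}.$$
Here we use that $(\partial_i\cdot\partial_j)$ is invertible over $\mathbb Q$. There is a similar decomposition for $\widehat X$. It is compatible with $\rho^*$, and away from the discriminant it is compatible with $W$.

The map $\rho$ is a proper map of smooth varieties, so $\rho_*\rho^*=|W|$. Hence $\rho^*$ is injective on $H^k(\mathbf M_c(R))_{\mathbb Q}$ for every $k$. In particular, these groups vanish for $k\le2$.

Let $u\in J(R)_{\mathbb Q}$. View $u$ as a class in the third summand of $H^3(\widehat X_R,\mathbb Q(2))$, and put $a=\rho_*u/|W|$. Away from the discriminant, $u$ is invariant, so $\rho^*a=u$ there. By (5.1) and density, the third component of $\rho^*a$ equals $u$ everywhere. Thus (5.2) is an isomorphism after tensoring with $\mathbb Q$.

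**Step 3: torsion.** By proper base change, $\mathbf M_c(R)\otimes^L\mathbb Q/\mathbb Z=R\Gamma_c(S_y,\mathbb Q/\mathbb Z(2))$. Combine (2.1), Step 2 and Lemma 4.2(2). We find that $H^k(\mathbf M_c(R))=0$ for $k\le2$, that $H^4(\mathbf M_c(R))$ is torsion free, and that there is an exact sequence
$$0\to H^2_c(S_y,\mathbb Q/\mathbb Z(2))\to H^3(\mathbf M_c(R))\to J(R)_{\mathbb Q}\to0.\tag{5.3}$$

Let $\mu$ be the group of roots of unity. The torsion subgroup of $J(R)$ is
$$\Big(\bigoplus_{t\mapsto y}\Lambda\otimes\mu\Big)^W=(\Lambda\otimes\mu)^{W_t}.$$
On the first term of (5.3), the map (5.2) is pullback to $\widetilde S_t$. By Lemma 4.2(2), it carries this term isomorphically onto the torsion subgroup of $J(R)$. The kernel of $J(R)\to J(R)_{\mathbb Q}$ is this same subgroup. So (5.3) shows that (5.2) is an isomorphism.

**Step 4: the degree.** By Steps 2 and 3, $H^4(\mathbf M_c(R))$ injects into $H^0(\operatorname{Spec}\widetilde R,\mathbb Z)$. The image consists of constant functions, whose value is the degree on the generic fibre. The smooth surjection $X^{reg}\to T$ has a section $x$ over $R$, and $\mathrm{cl}(x)$ has degree one. So $H^4(\mathbf M_c(R))=\mathbb Z$. ∎

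*Proof of Theorem 1.2.* By Proposition 4.4 and Lemma 5.1, it suffices to work on the smooth site. Theorem 5.2 gives the degree map and shows that $\mathcal Z^0\simeq BJ$. It also shows that $\mathcal Z^1$ is a $J$-gerbe. The map $\mathrm{cl}$ takes values in $\mathcal Z^1$. It remains to prove (2).

Keep the notation of the previous proof, and put $U=X^{reg}$ and $\widetilde U=U\times_T\widetilde T$. We may work locally on $T$, because local uniqueness will allow the local solutions to glue.

Choose a section $x_0$ of $U$. The objects $\mathrm{cl}(x_0)$ and $\tau(x_0)$ trivialize the two gerbes. The maps $\mathrm{cl}$ and $\tau$ then become $J$-torsors $P_{\mathrm{cl}}$ and $P_\tau$ on $U$. Put $P=P_\tau\otimes P_{\mathrm{cl}}^{-1}$. A pair as in (2) is the same as a $J$-torsor $Q$ on $T$ with an isomorphism $\pi^*Q\simeq P$. So we must prove two things:

- (i) $\pi_*(J|_U)=J$;
- (ii) $P$ is trivial locally on $T$.

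The complement of $\widetilde U$ in $\widehat X\setminus\partial$ consists of the exceptional curves over the discriminant, so it has codimension at least two. The boundary classes are independent in the Picard group of a fibre. Hence every unit on $\widetilde U$ comes from $\widetilde T$. Together with (3.2), this proves (i).

For (ii), pass to the strict henselization $R$. Over each component of $\operatorname{Spec}\widetilde R$ we have $\operatorname{Pic}(\widehat X)=\operatorname{Pic}(\widehat S_t)$, since the fibres are rational. Therefore $\operatorname{Pic}(\widetilde U)=\Lambda^\vee$ on each component.

A $J$-torsor on $U$ induces a $W$-equivariant $\mathbb T$-torsor on $\widetilde U$. By (3.2), the original torsor is the sheaf of invariant sections of the induced one. The class of the induced $\mathbb T$-torsor is determined by its first Chern class on a general fibre $S_y=\widetilde S_t$. This Chern class lies in
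$$H^2(S_y,\mathbb Z)\otimes\Lambda=\operatorname{End}(\Lambda).$$
We compute it for both torsors.

The fibre $S_y$ is contained in the orbit $G/\mathbb T$ of $t$. On it, $P_\tau$ is the restriction of $G\to G/\mathbb T$. The associated line bundles are the $\mathcal L_\lambda$. By (S3), its class is $\pm\mathrm{id}$.

The torsor $P_{\mathrm{cl}}$ is represented by the diagonal minus the constant section $x_0$. Under $\mathcal Z^0\simeq B\mathbb T$, reduction modulo $n$ is the Kummer boundary map. So the Chern class of $P_{\mathrm{cl}}$ modulo $n$ is, up to sign, the Künneth component of the diagonal in $H^2(S_y)\otimes H^2_c(S_y)$. By Poincaré duality, this component is the identity. Since $n$ is arbitrary, the class is $\pm\mathrm{id}$.

Both signs are constant, because the regular locus of $\mathfrak t$ is connected. We replace (5.2) by its negative, if necessary, so that they agree. Then the $\mathbb T$-torsor $\widetilde P$ induced by $P$ is trivial.

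The torsor $P$ is trivialized along $x_0$. Since units on $\widetilde U$ come from $\widetilde T$, this trivialization extends uniquely to a section of $\widetilde P$. By uniqueness the section is $W$-invariant, so it trivializes $P$. This proves (ii). ∎

### 5.2. Consequences

*Proof of Corollary 1.3.* Evaluate Theorem 1.2 on $Y\to\mathfrak C$ and take isomorphism classes. For the last assertion, evaluate it on $Y\times T$ for all schemes $T$ over $B$. ∎

**Framings.** Let $D\subset Y$ be a closed subscheme meeting every connected component of $Y$. It need not be reduced. Fix a regular Higgs bundle $\xi$ on $D$ with invariants $b|_D$. A *framing* of a Higgs bundle on $Y$ is an isomorphism of its restriction to $D$ with $\xi$. Put
$$\mathbf M_c(Y,D)=\operatorname{fib}\big(\mathbf M_c(Y)\to\mathbf M_c(D)\big).$$

**Corollary 5.3.** *Framed regular Higgs bundles with invariants $b$ are equivalent to cycles on $X_b$ with compact support in the fibres, equipped with a rational equivalence to $\mathrm{AJ}^{-1}(\xi)$ over $D$. If they exist, their isomorphism classes form a torsor under*
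$$H^4(\mathbf M_c(Y,D))\cong H^1\big(Y,\ker(J_b\to J_b|_D)\big).$$

*Proof.* Apply Theorem 1.2 to the fibre of $\mathcal Z(Y)\to\mathcal Z(D)$. The degree is determined by restriction to $D$. The map $J_b\to J_b|_D$ is surjective because $J$ is smooth. ∎

Suppose that $Y$ is a curve, $D$ is reduced, $G=SL_n$, and $\xi$ is diagonal with distinct eigenvalues. Then these framings are the diagonal framings of [LL], with the order of the eigenvalues fixed.

**Nilpotent Higgs fields.** At $b=0$, the variety $X_0$ has Kleinian singularities along a copy of $Y$.

**Corollary 5.4.** *Let $Y$ be smooth and projective. The group of cycles of degree zero in $H^4_c(X_0/Y,\mathbb Z(2))$ is*
$$H^1(Y,Z(G))\oplus\bigoplus_iH^1(Y,L^{1-d_i}).$$
*It acts simply transitively on the isomorphism classes of regular nilpotent Higgs bundles, when these exist. The second summand is killed by pullback to any resolution of $\overline X_0$. For a curve with $L=K_Y$, this summand is $B^\vee$.*

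*Proof.* The centralizer of a regular nilpotent element is the product of $Z(G)$ and a vector group. So $J_0=Z(G)\times\bigoplus_i L^{1-d_i}$, and Corollary 1.3 gives the first two assertions.

A class in the second summand is joined to zero by a family over $\mathbb A^1$, and $\mathbb Z(2)$ is $\mathbb A^1$-invariant on smooth varieties. This gives the third assertion. The last is Serre duality. ∎

So the continuous moduli of these T-branes are cycles on the singular variety. No smoothing is needed to define them, and a resolution does not detect them.

**Smooth fibrations in any dimension.** Let $Y$ be smooth, connected and projective. Let $D\subset Y$ be a smooth divisor, possibly empty. Assume that $X_b$ and $X_b|_D$ are smooth, and put $X^\circ=X_b\setminus\pi^{-1}(D)$.

**Corollary 5.5.** *Every Higgs bundle with invariants $b$ is regular. The cycle map identifies $H^4(\mathbf M_c(Y,D))$ with the compactly supported Deligne cohomology $H^4_{\mathcal D,c}(X^\circ,\mathbb Z(2))$, which sits in an exact sequence*
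$$0\to\frac{H^3_c(X^\circ,\mathbb C)}{F^2+H^3_c(X^\circ,\mathbb Z(2))}\to H^4_{\mathcal D,c}(X^\circ,\mathbb Z(2))\to\{a\in H^4_c(X^\circ,\mathbb Z(2)):a_{\mathbb C}\in F^2\}\to0.$$
*In particular, for $D=\emptyset$, the isomorphism classes of all Higgs bundles with invariants $b$ correspond bijectively to the Deligne classes of degree one on $X_b$.*

*Proof.* The first assertion is Lemma 4.3. The complex $\mathbf M_c(Y,D)$ is an iterated fibre of the complexes $\mathbf M$ attached to $\overline X_b$ and the $\partial_i$, over $Y$ and over the components of $D$. Proposition 2.4 applies to each of them. The property of having no cohomology in degrees $\le4$ is preserved by taking fibres. So the cycle map is bijective on $H^4$.

The same iterated fibre of Deligne complexes computes the compactly supported Deligne cohomology of $X^\circ$, because $\partial\cup\overline X_b|_D$ is a simple normal crossing divisor with complement $X^\circ$. The displayed sequence is the standard one for this group. The last assertion now follows from Corollary 1.3. ∎

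When $Y$ is a curve, the left-hand term is the intermediate Jacobian of $H_3(X^\circ)$. We then obtain, on points, the comparison between intermediate Jacobians and Prym varieties in the simply connected form used in [LL], for every ADE type.

When $Y$ is a surface and $L=K_Y$, the variety $X_b$ is a Calabi–Yau fourfold and the Higgs bundles are Vafa–Witten fields. The right-hand term records the flux and the left-hand term records the flat three-form field. This is the correspondence anticipated in [AEFS, §6.2], with integral coefficients.

## Appendix A. Riemann–Roch after base change

We prove Lemma 2.1 by the usual formal argument [FL], checking that it uses only the properties of $h$ listed in §2.2.

Let $\psi$ act on $h^{(j)}$ by $2^j$. It commutes with pullbacks. It also satisfies $\psi(ax)=\psi^2(a)\psi(x)$ for $a\in K_0(V)_{\mathbb Q}$, where $\psi^2$ is the second Adams operation. Let $\theta(i)\in K_0(V)_{\mathbb Q}$ be the Bott class of $i^*\Omega^1_{V'}-\Omega^1_V$. The Bott class is multiplicative and sends a line bundle $\ell$ to $1+\ell$, so $\theta(i)$ has rank $2^c$. We claim that
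$$\psi(i_*x)=i_*\big(\theta(i)\,\psi x\big).\tag{A.1}$$

The claim is stable under composition. For a projection $\mathbb P^N\times V'\to V'$, the projective bundle formula and the projection formula reduce it to the classical statement for $K_0$ of smooth varieties. The same is true for the zero section $s$ of a projective completion $q:\mathbb P(\mathcal N\oplus\mathcal O)\to V$, because $s_*x=s_*(1)\,q^*x$.

Now let $i$ be a closed immersion. Let $\mathcal M$ be the blow-up of $V'\times\mathbb P^1$ along $V\times\{\infty\}$. It comes with a projection $\phi:\mathcal M\to V'$ and a closed immersion $I:V\times\mathbb P^1\to\mathcal M$. The fibre over $0$ is $V'$. The fibre over $\infty$ is the union of the projective completion $E_1$ of the normal bundle and the blow-up $E_2$ of $V'$ along $V$. The image of $I$ is transversal to $V'$ and to $E_1$, and it misses $E_2$.

Pull $x$ back to $V\times\mathbb P^1$ and put
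$$a=\psi(I_*x)-I_*\big(\theta(I)\,\psi x\big)\in h(\mathcal M).$$
By base change and the case of a zero section, $a$ restricts to zero on $E_1$, on $E_2$ and on $E_1\cap E_2$. In $K_0(\mathcal M)$ we have
$$[\mathcal O_{V'}]=[\mathcal O_{E_1}]+[\mathcal O_{E_2}]-[\mathcal O_{E_1\cap E_2}].$$
So the projection formula gives $[\mathcal O_{V'}]\,a=0$. Hence $a|_{V'}=\phi_*([\mathcal O_{V'}]\,a)=0$, which is (A.1).

Finally, let $x\in h^{(j)}(V)$. On $K_0(V)_{\mathbb Q}\cdot x$, the operator $\theta(i)\psi$ is induced by $a\mapsto2^j\theta(i)\psi^2(a)$. This map is triangular for the codimension filtration, with diagonal entries $2^{j+c+k}$ for $0\le k\le\dim V$. By (A.1), the operator $\prod_k(\psi-2^{j+c+k})$ annihilates $i_*x$. Therefore $i_*x$ has weights at least $j+c$. ∎
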